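# Towers, Weil representations and the Fitting height conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A finite group $A$ acting by automorphisms on a finite soluble group $G$ is called *fixed-point-free* if $C_G(A)=1$. Write $h(G)$ for the Fitting height of $G$, and $\ell(A)$ for the number of prime factors of $|A|$, counted with multiplicity. A long-standing conjecture asserts that $h(G)\le \ell(A)$ whenever $A$ is nilpotent and fixed-point-free, whether or not $|A|$ and $|G|$ are coprime. Call a prime $r$ *tame* if $r>100$ and, when $|G|$ is even, $r$ is neither a Fermat nor a Mersenne prime. Our object is to prove the conjecture for every nilpotent group whose order is a product of tame primes (Theorem 7.2). Nothing is assumed about the structure of $G$, the class or rank of $A$, or the primes they share. The bound is best possible for every $A$ [**16**].

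The difficulties can be seen in the extraspecial tower $\mathrm{Sp}_2(\mathbf F_3)\ltimes E\ltimes Q^3$ of Glasby and Howlett [**7**]. Here $Q$ is the quaternion group, $Q^3$ is a central product of three copies of $Q$, and $E$ is extraspecial of order 27. An element $a$ of order 3 in $\mathrm{Sp}_2(\mathbf F_3)=\langle a\rangle\ltimes Q$ has no fixed point on $Q/Z(Q)$. It acts on $E/Z(E)$ as a transvection, so it has only two distinct eigenvalues in the Weil representation. After a twist by a linear character it has no fixed point on $Q^3/Z(Q^3)$ either. Thus one prime can serve two terms of a tower. A proof of the conjecture must control both Weil representations and unipotent actions.

We proceed as follows. We choose an irreducible character of each term of a tower in $G$, and try to make the centralizers in $A$ of the corresponding quotients decrease strictly. In the coprime case regular orbits allow this to be arranged one term at a time. In general a $p$-subgroup of $A$ may have only short orbits on a $p$-group. It must then be dealt with at an earlier term, and the demands made on one term by its successors may conflict. We therefore conjugate the characters by a random element of each term in turn, and show that a weighted sum of all the outstanding defects contracts on average.

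We do not settle the whole conjecture. If some prime divisor of $|A|$ is not tame then our estimates do not apply.

For coprime actions the conjecture was proved by Berger [**2**] when $A$ has no section $C_r\wr C_r$, and by Turull [**17**] when $A$ acts with regular orbits. The coprime case of our theorem follows from Turull's result. Without coprimality, Bell and Hartley [**1**] showed that nilpotency cannot be dropped. Dade [**3**] gave an exponential bound, and Jabara [**13**] a quadratic bound for cyclic $A$. The sharp bound is known when $|G|$ is odd and $A$ is abelian of squarefree exponent prime to 6 [**4**], and for certain "good" actions [**5**]. See [**9**] for a recent account. Our towers are those of Dade and Turull [**15**]. The orbit counts in Section 3 are of the kind found in [**14**, §4], and the use of tensor factors in Section 5 goes back to Berger. The weighting in Section 7 is in the spirit of Erdős and Selfridge [**6**].

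## 2. Basic properties of towers

All groups are finite and act on the right. From now on $G$ is soluble of Fitting height $h\ge1$, and $A$ is nilpotent and fixed-point-free, with all its prime divisors tame. The stabilizer of $x$ in $B$ is written $B_x$. If $L\trianglelefteq S$ then $C_B(S/L)$ consists of the $b\in B$ which normalize $S$ and satisfy $[S,b]\le L$.

For $C\le B\le A$ let $\ell_r(B:C)$ be the exponent of the prime $r$ in $|B:C|$, and put $\ell(B:C)=\sum_r\ell_r(B:C)$. Since $A$ is nilpotent,
$$\ell_r(B\cap D:C\cap D)\le \ell_r(B:C)\qquad\text{for all }D\le A.\tag{$*$}$$
Also, $B$ fixes a nonzero vector of a module of characteristic $p$ if and only if $O_{p'}(B)$ does.

We use the standard facts on coprime action and characters in [**8**] and [**12**], together with two others. First, suppose that $B$ acts coprimely on a $q$-group $S$, and that $Q\le Q'$ are invariant subgroups. A subgroup $D$ of $B$ fixes $|C_S(D):C_Q(D)|$ cosets of $Q$. A $B$-set is determined by such numbers of fixed points, so the $B$-sets $S/Q$ and $S/Q'\times Q'/Q$ are isomorphic (cf. [**10**]). Second, by a theorem of Wolf [**18**], a completely reducible nilpotent linear group on a finite vector space $W$ has order at most $|W|^2$.

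**2.1 Proposition.** *There are $A$-invariant subgroups $S_1,\dots,S_h$ of $G$, each normalizing the later ones, such that $S_k$ is a $p_k$-group, $p_k\ne p_{k+1}$, and the groups $P_h=S_h$ and $P_k=S_k/C_{S_k}(P_{k+1})$ are nontrivial. They may be chosen so that the following hold.*

(a) *$P_k'$ is central, $P_k'$ and $M_k=P_k/P_k'$ are elementary abelian, and $P_k$ has exponent $p_k$ if $p_k$ is odd. Moreover $P_1$ is abelian.*

(b) *If $k>1$ then $S_{k-1}$ centralizes $P_k'$ and fixes no nonzero vector of $M_k$.*

(c) *$O_{p_k'}(A)$ fixes no nonzero vector of $M_k$.*

*Proof.* Call a sequence as in the first sentence a *tower*. Every $A$-invariant subgroup of $G$ has $A$-invariant Sylow subgroups [**3**, Lemma 8.1], and this property passes to quotients. We deduce by induction on $h$ that there is a tower with $S_h\le F(G)$. The case $h=1$ is clear.

If $h>1$ then $G/F(G)$ acts faithfully and completely reducibly on $F(G)/\Phi(G)$. So there is a chief factor $M$ of $AG$, within some $O_p(G)$, such that $\bar G=G/C_G(M)$ has height $h-1$. Take a tower $\bar S_1,\dots,\bar S_{h-1}$ in $\bar G$. Then $p_{h-1}\ne p$, since $O_p(\bar G)=1$. Lift $\bar S_{h-1},\dots,\bar S_1$ in turn to invariant Sylow subgroups of their preimages. By the Frattini argument we may work at each stage in the normalizer of the subgroups already lifted. Put $S_h=O_p(G)$. Each $P_k$ with $k<h$ maps onto $\bar P_k$, so we have a tower.

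Now choose a tower with $\sum|S_k|$ minimal. Then $P_1$ is an irreducible $A$-module. Suppose inductively that $AS_1\cdots S_{k-2}$ is irreducible on $P_{k-1}/\Phi(P_{k-1})$. Then $S_{k-1}$ centralizes every proper $AS_1\cdots S_{k-1}$-invariant subgroup of $P_k$. For otherwise we could shrink $S_k$, altering $P_{k-1}$ only by factoring out part of its Frattini subgroup, and leaving the earlier $P_i$ unchanged. It follows that $P_k=[P_k,S_{k-1}]$, that $M_k$ is irreducible, and that (b) holds. By the three subgroups lemma $P_k'$ is central, and hence elementary abelian. If $p_k$ is odd then $x\mapsto x^{p_k}$ is an $S_{k-1}$-homomorphism into $P_k'$, and so is trivial.

Finally, $O_{p_k}(A)$ has no nontrivial fixed point on the $p_k$-group $C_{S_k}(O_{p_k'}(A))$. So this group is trivial, which gives (c). ∎

We fix such a tower, and form the semidirect products $\Gamma_0=A$ and $\Gamma_k=\Gamma_{k-1}\ltimes S_k$. Characters of $P_k$ will be regarded as characters of $S_k$.

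Let $\chi$ be a nonprincipal irreducible character of $P_k$, and put $E=S_k/\ker\chi$. If $\chi$ is linear then $|E|=p_k$. Otherwise $\chi$ lies over a nontrivial linear character $\zeta$ of $P_k'$, and $\zeta([x,y])$ defines an $S_{k-1}$-invariant alternating form on $M_k$. On the radical of this form the map $x\mapsto\zeta(x^{p_k})$ is an invariant homomorphism, so it is trivial by (b). Thus $E$ is extraspecial, and $E/Z(E)$ is a quotient $S_{k-1}$-module of $M_k$ carrying an invariant symplectic form.

## 3. Stabilizers of vectors

In this section $q$ is a prime divisor of $|G|$, and modules are finite-dimensional over $\mathbf F_q$. We write $\operatorname{av}_w$ for the average over all vectors $w$.

**3.1 Lemma.** *Let $B$ be an $r$-subgroup of $A$, and $W$ a nonzero $B$-module.*

(a) *If $W$ is irreducible, primitive and nontrivial, then $B$ induces a cyclic group which is semiregular and intransitive on the nonzero vectors. In particular $|W|>2r$.*

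(b) *No orbit of $B$ contains more than half of the vectors of $W$.*

(c) *If $B$ permutes the summands of a direct decomposition of $W$, and $N$ is the stabilizer of a nonzero summand $W_0$, then $\operatorname{av}_w\ell(B_w:N_w)\le 2^{2-r}$.*

*Proof.* In (a) every abelian normal subgroup of the induced group is cyclic. Since $r$ is odd, the group itself is cyclic, and so semiregular. Transitivity would give $q^n-1=r^a$, which forces $q=2$ and $r$ to be a Mersenne prime.

Suppose that $W$ is the direct sum of $r$ subspaces permuted transitively by $B$. Let $B_0$ be their common stabilizer, and suppose that each $B_0$-orbit on one of them has density at most $\delta$. Then each $B$-orbit on $W$ has density at most $r\delta^r$. If $B_w\not\le B_0$ then the $r$ components of $w$ lie in a single $B$-orbit, and the set of such $w$ has density at most $\delta^{r-1}$.

For (b) we may pass to an irreducible quotient. The result then follows from (a) in the primitive case, and by induction in the imprimitive case.

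For (c) choose a chain $N=B_0<B_1<\dots<B_n=B$ with indices $r$. Let $\delta_i$ be the largest density of a $B_i$-orbit on the sum of the $B_i$-translates of $W_0$. Then $\delta_0\le\frac12$ and $\delta_i\le r\delta_{i-1}^r\le\frac12\delta_{i-1}$. Now $\ell(B_w:N_w)$ is the number of $i$ with $B_w\cap B_i\not\le B_{i-1}$. Its average is therefore at most $\sum_i\delta_{i-1}^{r-1}\le2^{2-r}$. ∎

**3.2 Lemma.** *Let $F$ be a nontrivial section of some $P_k$ with cyclic centre. Put $t=p_k$ and $|F:Z(F)|=m^2$, and assume that $t\ne q$. Suppose that $N\le A$ acts on $F$, with $C=C_N(F)\ne N$. Let $W$ be a nonzero $(N\ltimes F)$-module all of whose irreducible $F$-submodules are faithful. Then:*

(a) *$\dim[W,g]\ge\frac13\dim W$ for all $g\in N\setminus C$;*

(b) *$|N:C|\le|W|^{1/7}$;*

(c) *every nonzero submodule of $W\otimes\overline{\mathbf F}_q$ has dimension at least $100$, and $m\ge100$ if $m>1$.*

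*Proof.* Choose $x\in F$ with $y=[x,g]\ne1$. Then $\dim[W,y]\le2\dim[W,g]$. Faithful irreducible characters of $F$ vanish off the centre, so $\dim C_W(y)\le(\dim W)/t$. This proves (a) when $t$ is odd. If $t=2$ then $g$ has odd order and $[F,g]$ is extraspecial. We may then choose $y$ of order 4, so that $C_W(y)=0$.

If $m=1$ then $N/C$ permutes the eigenspaces of $F$ freely. So every nonzero submodule has dimension at least $f=|N:C|>100$, and $f\le2^{f/7}\le|W|^{1/7}$.

Suppose that $m=t^n>1$. All submodules have dimension divisible by $m$, and $|W|\ge(t+1)^m$. If $t>100$ then
$$|N:C|\le|F|^{2n}=t^{4n^2+2n}\le t^{m/7}.$$
If $t<100$ then $N/C$ is a $t'$-group centralizing $Z(F)$, so it embeds in $\mathrm{Sp}_{2n}(\mathbf F_t)$. Its prime divisors are at most $m+1$, whence $m\ge100$. Wolf's theorem gives $|N:C|\le m^4$. This is at most $4^{m/7}$ for $m\ge100$, and at most $3^{m/7}$ for $m\ge128$, which covers the case $t=2$. ∎

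The constant in the next result does not depend on the order of $B$.

**3.3 Proposition.** *Suppose that $B\le A$ normalizes a subgroup $R$ of $S_k$, where $p_k\ne q$. Let $W$ be a $BR$-module on which $R$ acts through $P_k$. Let $L$ be the kernel of an irreducible $R$-submodule of $W$, and put $B^*=C_B(R/L)$. Then*
$$\operatorname{av}_w\ell(B_w:B^*_w)\le\tfrac1{80}.$$

*Proof.* Decompose $W$ by collecting together the irreducible $R$-submodules which have the same kernel. Then $B$ permutes the summands, and $N=N_B(L)$ is the stabilizer of the summand $W_0$ belonging to $L$. Applying 3.1(c) to each Sylow subgroup gives
$$\operatorname{av}_w\ell(B_w:N_w)\le\sum_{r>100}2^{2-r}<10^{-6}.$$
It remains to bound the average of $\ell(N_w:B^*_w)$. We may assume that $N\ne B^*$ and, by $(*)$, that $W$ is an irreducible $NR$-quotient of $W_0$. Put $F=R/L$, and use the notation of 3.2.

Suppose that $m=1$. Then $|N:B^*|$ divides $t-1$, so $t\ge203$ and $\ell(N:B^*)\le\log_{101}t$. Each nonzero $F$-orbit has $t$ points, and its stabilizer in $N$ acts on it as a nilpotent subgroup of $\mathrm{AGL}_1(t)$. Such a subgroup either consists of translations, or fixes one point and is semiregular on the others. So at most one point of the orbit has $N_w\not\le B^*$. The average is therefore at most
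$$\bigl(t^{-1}+|W|^{-1}\bigr)\log_{101}t\le 2t^{-1}\log_{101}t<0.012.$$

Suppose that $m>1$. The image of $B^*$ in $\mathrm{GL}(W)$ is normal in that of $NR$, so it is completely reducible. It commutes with $F$, so $W$ is a sum of $m$ isomorphic $B^*$-modules. By Wolf's theorem its order is at most $|W|^{2/m}$. By 3.2 the density of the $w$ with $N_w\not\le B^*$ is at most $|W|^{1/7+1/50-1/3}<|W|^{-1/6}$. Since $\ell(N:B^*)\le\log_2|W|$ and $|W|\ge3^{100}$, the average is less than $10^{-5}$. ∎

## 4. Coprime action on a term of the tower

Fix $k$, and write $S=S_k$ and $q=p_k$. Let $\chi$ be a nonprincipal irreducible character of $P_k$, and put $E=S/\ker\chi$. Let $B$ be an $r$-subgroup of $A$, where $r\ne q$. We assume that $B$ normalizes a subgroup $Q$ of $S$ and fixes a linear constituent $\lambda$ of $\chi_Q$. Put $C=C_B(E)$.

By a *factor* we mean an irreducible $B$-module $Q''/Q'$, where $Q\le Q'\trianglelefteq Q''\le S$ and both subgroups are $B$-invariant. By Section 2, every factor is a direct factor of the $B$-set $S/Q$.

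If $E$ is extraspecial then the image of $Q$ in $E/Z(E)$ is totally isotropic. Indeed $[Q,Q]$ acts by scalars in the representation affording $\chi$, and lies in $\ker\lambda$.

**4.1 Lemma.** *If $B\ne C$ then there is a nontrivial factor in which $C$ fixes a nonzero vector.*

*Proof.* Suppose not. Choose a chain $Q=Q_0\triangleleft\dots\triangleleft Q_n=S$ whose quotients $W_i=Q_i/Q_{i-1}$ are factors. Choose $\xi_i\in\mathrm{Irr}(Q_i)$, each lying under the next, with $\xi_0=\lambda$ and $\xi_n=\chi$. Then $C$ fixes every $\xi_i$, since it centralizes $Q_i/(Q_i\cap\ker\chi)$.

Suppose that $B$ fixes $\xi_{i-1}$. The irreducible characters of $Q_i$ over $\xi_{i-1}$ form one orbit under multiplication by $\mathrm{Irr}(W_i)$, and $B$ fixes one of them. As a $B$-set they therefore form a quotient module of $W_i^*$. In it $\xi_i$ is a $C$-fixed vector, so by our assumption $\xi_i$ is fixed by $B$. By induction $B$ fixes $\chi$.

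If $\chi$ is linear then $B=C$. Otherwise let $I$ be the image of $Q$ in $U=E/Z(E)$. The composition factors of $U/I$ are centralized by $C$, and hence by $B$. So $B$ centralizes $(U/I)^*\cong I^\perp$, which contains $I$. Thus $B$ centralizes $U$ and $E$, and again $B=C$. ∎

**4.2 Proposition.** *As $y$ ranges over $S/Q$, we have $\operatorname{av}_y\ell(B_y:C_y)\le\frac1{200}\,\ell(B:C)$.*

*Proof.* We use induction on $|B|$, and may assume that $B\ne C$. Take a factor $W$ as in 4.1. It is induced from a primitive module $W_0$ for some subgroup $N$. This module is nontrivial, since $W$ is irreducible and nontrivial. Put $B_1=C_N(W_0)$ and $a=\ell(N:B_1)\ge1$.

After replacing $W_0$ by a translate, some $C$-fixed vector has a nonzero component in $W_0$. Then $C\cap N\le B_1$ by 3.1(a), and $(*)$ gives
$$\ell(B_1:B_1\cap C)=\ell(N:N\cap C)-a\le\ell(B:C)-a .$$
If $w$ has a nonzero component in $W_0$ then $N_w\le B_1$. So by 3.1,
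$$\operatorname{av}_w\ell(B_w:B_w\cap B_1)\le2^{2-r}+a/|W_0|\le a/200 .$$
Since $W$ is a direct factor of the $B$-set $S/Q$, the same bound holds for $\operatorname{av}_y\ell(B_y:B_y\cap B_1)$. Adding the inductive estimate for $B_1$ completes the proof. ∎

## 5. Flags and Weil representations

Let $\chi_1,\dots,\chi_h$ be nonprincipal irreducible characters of $P_1,\dots,P_h$. Put
$$E_k=S_k/\ker\chi_k,\qquad K_k=C_A(E_k),\qquad Y_k=\mathrm{Hom}(E_k,\mathbf F_{p_k})\le M_k^*.$$
For $k<h$ let $V_k$ be the $\chi_k$-homogeneous component of $M_{k+1}^*\otimes\overline{\mathbf F}_{p_{k+1}}$. Here $\chi_k$ is read as a Brauer character.

We call the sequence a *flag* if $Y_{k+1}$ has nonzero projection on $V_k$ for every $k<h$. By 2.1(b), a flag can be obtained by choosing $\chi_h,\chi_{h-1},\dots$ in turn.

Let $D$ be the stabilizer of $\chi_k$ in $A$. The sum of the $A$-translates of $V_k$ is induced from the $D$-module $V_k$. So by 2.1(c), $D$ fixes no nonzero vector of $V_k$. When $\chi_k$ is linear we have $K_k=D$. In the extraspecial case the Weil representation is needed to pass from $D$ to $K_k$.

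**5.1 Proposition.** *Suppose that $k<h$ and that a flag satisfies $\ell(K_i)\le\ell(A)-i$ for $1\le i\le k$, with equality when $i=k$. Then $K_k$ fixes no nonzero vector of $V_k$.*

*Proof.* We use induction on $k$, and may assume that $E=E_k$ is extraspecial. Then $k>1$. Put $p=p_k$ and $U=E/Z(E)\cong Y_k$.

Write $U=U_0\perp U_1\perp\cdots$ by collecting together irreducible $S_{k-1}$-submodules which are isomorphic or dual. Number the summands so that $U_0$ involves $\chi_{k-1}$. They are permuted by $D$. Let $N$ be the stabilizer of $U_0$, and put $C=N\cap K_{k-1}$ and $K=C_N(U_0)$. The irreducible submodules of $U_0$ are faithful for $E_{k-1}$. So $N$ acts on $E_{k-1}$, and $K_k\le K\le C\le K_{k-1}$.

If $K\ne K_k$ then $K=K_{k-1}$, and this group has length $\ell(A)-(k-1)$. It fixes nonzero vectors of $V_{k-1}$, contrary to the inductive hypothesis. Hence $K=K_k$. Similarly, if $C\ne K$ then $C=K_{k-1}$ and $|C:K|$ is a prime $r$. In that case $C$ fixes no nonzero vector of $V_{k-1}$, and hence none of $U_0$. In particular $r\ne p$.

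Put $v=|U_0|^{1/2}$. We claim that
$$|N:K|<v\qquad\text{and}\qquad\sum_{1\ne g\in N/K}|C_{U_0}(g)|^{1/2}<v.\tag{$\dagger$}$$
Suppose first that $N=C$. We need only show that $r<v$ when $C\ne K$. Now $r$ divides $p^i\pm1$ for some $p^i\le v$. So $r\ge v$ would force $r=v+1$ and $p=2$, making $r$ a Fermat prime.

Suppose next that $N\ne C$, so that 3.2 applies to $U_0$. The group $C/K$ is central in $N/K$. By 3.2(c) its eigenspaces have dimension at least 100, and so $|C:K|\le|U_0|^{1/100}$. By 3.2(b) we get $|N:K|<|U_0|^{1/6}=v^{1/3}$. By 3.2(a) each term of the sum is at most $v^{2/3}$. This proves $(\dagger)$.

Replace $D$, $N$ and $K$ by their Hall $p_{k+1}'$-subgroups. This preserves $(\dagger)$ and the existence of fixed vectors. Lift $V_k$ to a complex $DE$-module $V$, and suppose that $K$ fixes a nonzero vector of $V$.

Let $\mathcal A_i\subseteq\mathrm{End}\,V$ be spanned by the preimage of $U_i$ in $E$. These are commuting full matrix algebras, permuted by $D$ and centralized by $K$. Write $V=X\otimes X'$ with $\mathcal A_0=\mathrm{End}\,X$, so that $\dim X=v$. Each $g\in N$ acts as $\omega(g)\otimes\omega'(g)$, where $\omega$ is a unitary projective representation of $N/K$ with $\omega(1)=1$. This is the Weil representation.

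Conjugation by $\omega(g)$ permutes, up to roots of unity, a basis of $\mathcal A_0$ indexed by $U_0$. Hence $|\mathrm{tr}\,\omega(g)|^2\le|C_{U_0}(g)|$ (cf. [**11**]). By $(\dagger)$ and the orthogonality relations, $\omega$ contains every irreducible projective representation of $N/K$ which has the same factor set. Let $e\in\mathcal A_0$ be an $N$-invariant projection onto the sum of one copy of each. Its rank is at most $|N:K|<v$, so $e\ne1$.

Let $1=a_1,a_2,\dots,a_n$ represent the cosets of $N$ in $D$, and put
$$f=\prod_{i=2}^n(1-e)^{a_i}.$$
Then $ef$ is an $N$-invariant idempotent, and its conjugates under $a_1,\dots,a_n$ are mutually orthogonal. So $V$ contains the module induced from the $N$-module $Vef=Xe\otimes X'f$.

Now $f$ is a nonzero idempotent in a full matrix algebra which acts on $X'$ and commutes with $K$. So $K$ has nonzero fixed vectors in $X'f$. They afford a projective representation of $N/K$ whose factor set is inverse to that of $\omega$. By the choice of $e$, it follows that $N$ fixes a nonzero vector of $Xe\otimes X'f$. Thus $D$ fixes a nonzero vector of $V$, which is a contradiction. ∎

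## 6. Estimating the defects

Fix a flag. We shall measure progress by the subgroups
$$T_0=A,\qquad T_k=O_{p_k'}(K_k)\times O_{p_k}(T_{k-1}),$$
which ignore the action of $p_k$-elements on $P_k$. Define the *gain*, the *defect* and the *excess* by
$$g_k=\ell(T_{k-1}:T_{k-1}\cap T_k),\qquad d_k=\ell(K_k:K_k\cap T_{k-1}),\qquad e_k=\ell(A)-\ell(T_k)-k.$$
Let $g_k^r$ be the contribution of the prime $r$ to $g_k$. Comparing Sylow subgroups, we find that
$$0\le e_{k-1}+g_k-1-e_k\le d_k,\qquad \ell(K_k)\le\ell(A)-k-e_k+d_k.\tag{$\ddagger$}$$
Our aim is to arrange that $e_h\ge0$.

To anticipate the defect $d_l$, where $2\le l\le h$, we define subgroups $H^*_{l,k}\le H_{l,k}\le\Gamma_k$ for $k=l-1,\dots,0$. Begin with $H_{l,l-1}=C_{\Gamma_{l-1}}(E_l)$. Given $H=H_{l,k}$ with $k\ge1$, put $Q=H\cap S_k$. Choose an irreducible constituent $\xi$ of the restriction of $\chi_k$ to $Q$, to be called the *label*. Then define
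$$H^*_{l,k}=C_H(Q/\ker\xi),\qquad H_{l,k-1}=H^*_{l,k}S_k\cap\Gamma_{k-1}.$$
Finally put $H^*_{l,0}=H_{l,0}$.

The subgroup $Q^*=H^*_{l,k}\cap S_k$ is the preimage of the centre of $Q/\ker\xi$. So $\xi$ lies over a unique linear character $\lambda$ of $Q^*$. This is a constituent of $\chi_k$, and it is fixed by $H^*_{l,k}$.

When $k=l-1$ the group $Q$ centralizes $Y_l$, and so fixes a nonzero vector of $V_{l-1}$. In this case we take the label to be the principal character. The remaining labels are chosen by means of the following lemma.

**6.1 Lemma.** *Let $k\ge2$, put $R=H_{l,k-1}\cap S_{k-1}$, and let $W$ be the quotient of $M_k$ by the image of $Q^*$. Then $\chi_{k-1}$ has an irreducible constituent $\eta$ on $R$ which either is principal or has the same kernel as an irreducible $R$-submodule of $W$.*

*Proof.* The group $H^*_{l,k}S_k$ contains $R$ and preserves the image of $Q^*$ in $M_k$.

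Suppose that $\chi_k$ is linear, and regard it as a vector of $M_k^*$. Its restriction to the image of $Q^*$ is $\lambda$, which is fixed by $R$. Hence $[\chi_k,R]\subseteq W^*$. Since $\chi_k$ has nonzero projection on $V_{k-1}$, it has a nonzero $\eta$-component for some constituent $\eta$ of $\chi_{k-1}$ on $R$. If $\eta$ is not principal then this component lies in $W^*\otimes\overline{\mathbf F}_{p_k}$.

Otherwise every constituent $\eta$ occurs in $U=E_k/Z(E_k)$. The image $I$ of $Q^*$ in $U$ is $R$-invariant and totally isotropic. So $\eta$ or $\bar\eta$ occurs in $U/I$, which is a quotient of $W$. ∎

Now define
$$d^r_{l,k}=\ell_r(A\cap H^*_{l,k}:T_k\cap H^*_{l,k}).$$
Then $d^r_{l,0}=0$ and $\sum_rd^r_{l,l-1}=d_l$.

By *twisting by $y\in S_k$* we mean conjugating by $y$ the characters $\chi_j$ with $j>k$, and the subgroups $H_{l,j}$ and $H^*_{l,j}$ with $j\ge k$, together with their labels. The result is again a flag with subgroups as above. Twisting does not alter $\chi_j$ or $T_j$ for $j\le k$. Nor does it alter $H_{l,j}$, $H^*_{l,j}$ or $d^r_{l,j}$ for $j<k$. We write $d^r_{l,k}(y)$, $g_{k+1}(y)$ and so on for values after twisting.

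**6.2 Proposition.** *Let $1\le k<l\le h$. There are nonnegative functions $z^r$ and $x^r$ on $S_k$ such that $d^r_{l,k}(y)\le z^r(y)+x^r(y)$ and*
$$\operatorname{av}_y\sum_rz^r(y)\le\tfrac1{80},\qquad x^{p_k}(y)\le d^{p_k}_{l,k-1},\qquad \operatorname{av}_y x^r(y)\le\tfrac1{200}\bigl(d^r_{l,k-1}+g^r_k\bigr)\quad(r\ne p_k).$$

*Proof.* Write $H^*=H^*_{l,k}$, and put $B=A\cap H_{l,k-1}$ and $B^*=A\cap H^*_{l,k-1}$. The group $B$ acts on the set $\Omega$ of right cosets of $H^*$ in $H^*S_k$. The stabilizer $B_y$ of the coset $H^*y$ is $A\cap(H^*)^y$. We take
$$z^r(y)=\ell_r(B_y:B^*_y),\qquad x^r(y)=\ell_r(B^*_y:B^*_y\cap T_k).$$
Clearly $d^r_{l,k}(y)\le z^r(y)+x^r(y)$.

If $k=1$, or if the label $\eta$ used to define $H^*_{l,k-1}$ is principal, then $B=B^*$ and $z^r=0$. Otherwise let $R$ and $W$ be as in 6.1. The set $\Omega$ maps onto an affine space over $W$, and hence onto one over $W/C_W(R)$. In the latter $R$ has exactly one fixed point, so $BR$ acts linearly on it. A uniformly distributed $y$ gives a uniformly distributed vector $w$, with $B_y\le B_w$. The first estimate now follows from 3.3 and $(*)$.

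The second estimate follows from $(*)$, since $T_k$ and $T_{k-1}$ have the same Sylow $p_k$-subgroup.

Let $r\ne p_k$. Since $|\Omega|$ is a power of $p_k$, the group $O_r(B^*)$ fixes a point of $\Omega$. It therefore normalizes an $S_k$-conjugate of $Q^*$ and fixes the corresponding conjugate of $\lambda$. So 4.2 applies, and gives
$$\operatorname{av}_yx^r(y)\le\tfrac1{200}\,\ell_r(B^*:B^*\cap T_k).$$
By $(*)$ we have $\ell_r(B^*:B^*\cap T_k)\le\ell_r(B^*:B^*\cap T_{k-1})+g^r_k$, which is $d^r_{l,k-1}+g^r_k$. ∎

When there is no excess we also need to be sure of a gain.

**6.3 Proposition.** *Suppose that $k<h$, that $d_i\le e_i$ for $1\le i\le k$, and that $e_k=0$. Then $g_{k+1}(y)=0$ for at most one fiftieth of the elements $y\in S_k$.*

*Proof.* By $(\ddagger)$ we have $\ell(K_i)\le\ell(A)-i$ for $i\le k$. Since $d_k=0$ we also have $K_k\le T_k$. Choose $\mu\in Y_{k+1}$ with nonzero projection on $V_k$. If $g_{k+1}(y)=0$ then $O_{p_{k+1}'}(T_k)$ fixes $\mu^y$. If $K_k=T_k$ then 5.1 shows that this never happens.

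Otherwise there is a $p_k$-element $a\in T_k\setminus K_k$. Then $p_k$ divides $|A|$, so $p_k>100$. It suffices to count the $y\in P_k$ for which $a$ fixes $\mu^y$, and we may assume that $a$ fixes $\mu$. The condition is then that $y^ay^{-1}$ lies in the stabilizer of $\mu$ in $P_k$.

By 2.1(a), the addition $x+y=xy[y,x]^{1/2}$ makes $P_k$ a vector space over $\mathbf F_{p_k}$. Subgroups are subspaces, automorphisms are linear, and multiplication is a polynomial map of degree at most 2. So our condition is a system of equations of degree at most 2 in $y$. It holds either for all $y$, or for a proportion at most $2/p_k<1/50$.

If it held for all $y$ then $a$ would centralize the $P_k$-module generated by $\mu$. This module involves $\chi_k$, so $[S_k,a]\le\ker\chi_k$. That contradicts $a\notin K_k$. ∎

## 7. The height of a tower

Define weights $w^r_{l,k}$, for $0\le k<l\le h$, by $w^r_{l,l-1}=2$ and
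$$w^r_{l,k-1}=\begin{cases}3\,w^r_{l,k}&\text{if }r=p_k,\\[2pt] \frac3{200}\,w^r_{l,k}&\text{if }r\ne p_k.\end{cases}$$
Consecutive primes in the tower are distinct, so the factor 3 never occurs twice in succession. Hence for each $k$,
$$\sum_{l>k}\max_rw^r_{l,k}\le(2+6)\sum_{i\ge0}\Bigl(\frac9{200}\Bigr)^i<8.4 .$$
Put
$$\Phi_k=\sum_{l>k+1}\sum_rw^r_{l,k}\,d^r_{l,k}.$$
Adding the terms with $l=k+1$ would contribute $2d_{k+1}$. We multiply the estimates of 6.2 by $w^r_{l,k}$, and sum over $r$ and over $l>k$. This gives
$$\operatorname{av}_{y\in S_k}\bigl(2d_{k+1}(y)+\Phi_k(y)\bigr)\le\tfrac13\Phi_{k-1}+8.4\Bigl(\frac1{80}+\frac{g_k}{200}\Bigr).\tag{§}$$

**7.1 Proposition.** *After twisting by suitable elements of $S_1,\dots,S_{h-1}$ in turn, we have*
$$d_k\le e_k\qquad\text{and}\qquad\Phi_{k-1}\le e_k+1\qquad\text{for }1\le k\le h.$$

*Proof.* We have $d_1=0$, $\Phi_0=0$ and $e_0=0$. By 2.1(c) the group $O_{p_1'}(A)$ does not fix $\chi_1$, so $g_1\ge1$ and $e_1\ge0$. Thus the inequalities hold for $k=1$.

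Suppose that they hold up to some $k<h$. Twisting by an element of $S_k$ does not disturb them. By $(\ddagger)$ we have $g_k\le e_k+1+d_k\le2e_k+1$. So (§) gives
$$\operatorname{av}_y\bigl(2d_{k+1}(y)+\Phi_k(y)\bigr)<0.42\,e_k+0.49 .$$

If $e_k\ge1$ we can therefore twist so that $2d_{k+1}+\Phi_k<e_k$. Then $2d_{k+1}\le e_k-1$, and $(\ddagger)$ yields
$$e_{k+1}\ge e_k-1-d_{k+1}\ge d_{k+1},\qquad \Phi_k<e_k-2d_{k+1}\le e_{k+1}+1 .$$

If $e_k=0$ then $2d_{k+1}(y)+\Phi_k(y)<1$ for more than half of the elements $y$. By 6.3, one of these also has $g_{k+1}(y)\ge1$. After twisting by it we have $d_{k+1}=0$ and $\Phi_k<1$, and $e_{k+1}\ge0$ by $(\ddagger)$. ∎

Taking $k=h$ gives $0\le e_h=\ell(A)-\ell(T_h)-h$. We have therefore proved the following theorem.

**7.2 Theorem.** *Let $A$ be a finite nilpotent group acting on a finite soluble group $G$ with $C_G(A)=1$. Suppose that every prime divisor of $|A|$ exceeds $100$ and, if $|G|$ is even, that none of them is a Fermat or Mersenne prime. Then*
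$$h(G)\le\ell(A).$$

Mersenne primes were excluded only for 3.1(a), and Fermat primes only for the first case of $(\dagger)$. These are the familiar exceptions in theorems of Hall–Higman type. The number 100 has not been optimized. Some lower bound is needed for this method, because a random vector is too often fixed by an element of small order. The conjecture for groups $A$ whose order is divisible by the remaining primes is not decided here.

## References

**1.** S. D. Bell and B. Hartley, A note on fixed-point-free actions of finite groups, *Quart. J. Math. Oxford* (2) **41** (1990), 127–130.

**2.** T. R. Berger, Nilpotent fixed point free automorphism groups of solvable groups, *Math. Z.* **131** (1973), 305–312.

**3.** E. C. Dade, Carter subgroups and Fitting heights of finite solvable groups, *Illinois J. Math.* **13** (1969), 449–514.

**4.** G. Ercan and İ. Ş. Güloğlu, Fixed point free action on groups of odd order, *J. Algebra* **320** (2008), 426–436.

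**5.** G. Ercan, İ. Ş. Güloğlu and E. Jabara, Good action on a finite group, arXiv:1911.06588.

**6.** P. Erdős and J. L. Selfridge, On a combinatorial game, *J. Combin. Theory Ser. A* **14** (1973), 298–301.

**7.** S. P. Glasby and R. B. Howlett, Extraspecial towers and Weil representations, *J. Algebra* **151** (1992), 236–260.

**8.** D. Gorenstein, *Finite Groups*, Chelsea, New York, 1980.

**9.** İ. Ş. Güloğlu and G. Ercan, Fixing size and Fitting height, arXiv:2606.07242.

**10.** B. Hartley and A. Turull, On characters of coprime operator groups and the Glauberman character correspondence, *J. Reine Angew. Math.* **451** (1994), 175–219.

**11.** R. Howe, On the character of Weil's representation, *Trans. Amer. Math. Soc.* **177** (1973), 287–298.

**12.** I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, New York, 1976.

**13.** E. Jabara, The Fitting length of finite soluble groups II: fixed-point-free automorphisms, *J. Algebra* **487** (2017), 161–172.

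**14.** O. Manz and T. R. Wolf, *Representations of Solvable Groups*, Cambridge University Press, 1993.

**15.** A. Turull, Fitting height of groups and of fixed points, *J. Algebra* **86** (1984), 555–566.

**16.** A. Turull, Examples of centralizers of automorphism groups, *Proc. Amer. Math. Soc.* **91** (1984), 537–539.

**17.** A. Turull, Fixed point free action with regular orbits, *J. Reine Angew. Math.* **371** (1986), 67–91.

**18.** T. R. Wolf, Solvable and nilpotent subgroups of $\mathrm{GL}(n,q^m)$, *Canad. J. Math.* **34** (1982), 1097–1111.
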